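\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}

\title{White Noise and the K${\bf d}$V Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fifth and seventh order equations of the KdV hierarchy on $\R$ have renormalized flows which preserve white noise. These are limits of flows generated by the diagonal Green function, and seven is the highest order at which the limit exists. On $\T$, with counterterms that depend on the conserved quantities, every equation of the hierarchy has a flow on $H^{-1}$, and all of these flows preserve white noise.
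\end{abstract}

\maketitle

\section{The K${\rm d}$V Hierarchy and White Noise}

The KdV hierarchy is the sequence of equations
\begin{equation}\label{hier}
u_t=K_m(u)=(-4)^{m+1}r_{m+1}',\qquad m=0,1,2,\dots,
\end{equation}
where $r_0=\frac12$, and $r_1,r_2,\dots$ are the differential polynomials without constant term given by $4r_{n+1}'=r_n'''-4ur_n'-2u'r_n$. The $m$th equation has order $2m+1$:
\[
K_0=u',\qquad K_1=-u'''+6uu',\qquad K_2=u^{(5)}-10uu'''-20u'u''+30u^2u'.
\]
Write $Q$ for white noise on $\R$, the law of the derivative of a two-sided Brownian motion, and $Q_0$ for mean zero white noise on $\T=\R/\mathbb Z$. For $m=1$ both are invariant.

\begin{thm}\label{qv} (Quastel and Valk\'o \cite{QV}; see also Oh \cite{Oh}) The KdV flow on $H^{-1}(\T)$ of Kappeler and Topalov \cite{KT} preserves $Q_0$.
\end{thm}

\begin{thm}\label{kmv} (Killip, Murphy and Vi\c san \cite{KMV}) KdV generates a one-parameter group of $Q$-preserving transformations, obtained as a limit of regularized flows.
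\end{thm}

We study the same question for all $m$. Let $\mathcal C$ be the space of real distributions on $\R$ with a continuous primitive, and put
\[
[u]_n=\sup_{n\le a\le b\le n+1}\Big|\int_a^bu\Big|,\qquad \|u\|=\sup_{n\in\mathbb Z}[u]_n,\qquad d(u,\tilde u)=\sum_n2^{-|n|}\min(1,[u-\tilde u]_n).
\]
Then $(\mathcal C,d)$ is complete and separable, and carries $Q$. Let $\mathbb H=\{k:\re k>0,\ \im k\ne0\}$. For $k\in\mathbb H$ let $\psi_\pm$ be solutions of $\psi''=(u+k^2)\psi$ which are square integrable at $\pm\infty$. They are unique up to constants when $u\in\mathcal C$ is periodic, and also for $Q$-almost every $u$ (the limit point case; see \cite{DL}). The Weyl functions and the diagonal Green function are
\[
m_\pm=\mp\psi_\pm'/\psi_\pm,\qquad g_k=(m_++m_-)^{-1}.
\]
For smooth periodic $u$ one has $g_k\sim\sum_nr_nk^{-2n-1}$ as $k\to\infty$ along rays.

A {\it resolvent field} is a finite sum $X(u)=\sum_kc_kg_k'$, with {\it nodes} $k\in\mathbb H$ and $c_{\bar k}=\overline{c_k}$. Its flow $e^{tX}$ is defined $Q$-almost surely and preserves $Q$ (Section \ref{flows}). A {\it regularization} of $K_m$ is a sequence of resolvent fields
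\begin{equation}\label{reg}
X_N=N^{2m+3}\sum_{k\in\K}b_k\,g_{Nk}',\qquad N=2,4,8,\dots,
\end{equation}
where $\K\subset\mathbb H$ is finite and closed under conjugation, and
\begin{equation}\label{mom}
\sum_{k\in\K}b_kk^{-n}=(-4)^{m+1}\delta_{n,2m+3},\qquad 3\le n\le 2m+3.
\end{equation}
This Vandermonde system is solvable once $\K$ has at least $2m+1$ points. It implies that $X_N(u)\to K_m(u)$ for smooth periodic $u$.

\begin{thm}\label{main} Let $u$ be white noise on $\R$, and let $X_N$ be a regularization of $K_m$, $m\ge1$.

(a) If $m\le3$, then $e^{tX_N}u$ converges in probability, uniformly for bounded $t$, to a limit $\mathcal S^{(m)}_tu$ which is independent of the regularization. The $\mathcal S_t^{(m)}$ are commuting one-parameter groups of transformations which preserve $Q$, and $t\mapsto\mathcal S_t^{(m)}u$ has a continuous version.

(b) These limits obey the Lax evolution of order $2m+1$, in the following sense. For each $t$ there is almost surely an entire function $T:\C\to SL_2(\C)$, real on $\R$, such that for all $\kappa\in\mathbb H$ the Weyl functions at $x=0$ satisfy
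\begin{equation}\label{lax}
T(\kappa^2)\binom{1}{\mp m_\pm(\kappa;u)}=\Lambda_\pm(\kappa)\binom{1}{\mp m_\pm(\kappa;\mathcal S^{(m)}_tu)}
\end{equation}
with scalars $\Lambda_\pm$. As $\kappa\to\infty$ along any ray in $\mathbb H$ we have, in probability,
\begin{equation}\label{order}
\log|\Lambda_-/\Lambda_+|=2(-4)^m\,t\,\re\kappa^{2m+1}+o(|\kappa|^{2m+1}).
\end{equation}

(c) If $m\ge4$, there is no interval of times on which $e^{tX_N}u$ converges in probability. This remains so after adding to $X_N$ any counterterm $\sum_{j<m}a_j(N)X^{(j)}_N$, where $a_j(N)\in\R$ and $X_N^{(j)}$ is a regularization of $K_j$.
\end{thm}

On the circle there are nonconstant conserved quantities, and using them as coefficients of the counterterms removes the restriction on the order. Let $H_0^{-1}$ be the mean zero subspace of $H^{-1}(\T)$.

\begin{thm}\label{circle} (a) Under $Q_0$, conditionally on the KdV actions, the angles belonging to the nonzero actions are independent and uniform.

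(b) For every $m\ge1$ there are real functions $b_0,\dots,b_{m-1}$ of the actions, defined for smooth mean zero $u$, such that the flow of $u_t=K_m+\sum_{j<m}b_jK_j$ extends to a continuous flow on $H^{-1}_0$. The extension preserves $Q_0$.
\end{thm}

{\it Remarks.} 1. For $m=1$, Theorem \ref{main}(a) is Theorem \ref{kmv} with a slightly different regularization. The flow of Theorem \ref{kmv} was recently shown to be mixing \cite{ZL}. We know of no earlier construction for $m\ge2$ with white noise data. The higher equations are well-posed in $H^{-1}(\R)$ \cite{BKV,KKL}, but white noise does not decay. The non-decaying data of \cite{KKZ} are functions bounded from above.

2. Theorem \ref{circle}(a) contains Theorem \ref{qv}, because KdV rotates the angles at rates determined by the actions. Counterterms are needed in (b): Kappeler and Molnar \cite{KM} showed that the flow of $K_2$ on $\T$ has no continuous extension below $L^2$. They also extended its frequencies, less a divergent term, to $H^s$ for $s>-1$. That is the closest precedent for (b).

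3. The conditions (\ref{mom}) with even $n$ do not affect the limit for smooth $u$. For white noise they carry out the renormalization, as in the Pauli--Villars method; see Lemma \ref{mean}.

4. Here is a heuristic for the threshold. A wave packet of frequency $N$ with $\int u^2=E$ displaces the low frequency waves that it overtakes by about $EN^{-4}$. In unit time the $m$th flow carries a stretch of length $N^{2m}$ of such packets past the origin, and for white noise the corresponding $E$ fluctuates by $N^{m+1/2}$. The displacement therefore fluctuates by $N^{m-7/2}$, which is small exactly when $m\le3$. The rigorous version is Proposition \ref{key} together with Lemma \ref{shift}.

5. Part (c) of Theorem \ref{main} concerns approximation by resolvent flows (see Theorem \ref{dich} for a more general form). It does not exclude every other notion of solution. Nor do we prove that (b) characterizes the flows.

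6. Approximation by resolvent flows is the method of Killip and Vi\c san \cite{KV}. Complex nodes and the passage from large circles to the line come from \cite{KMV}, and combinations of such flows are applied to the hierarchy in \cite{BKV,KKL}. Viewing a flow as an entire matrix acting on Weyl functions is also a known idea; see \cite{Re}. Our use of (\ref{flux}) is a stationary analogue of local smoothing as in \cite{BKV}, and the lower bound in Lemma \ref{shift} is an argument of Mazur's type \cite{Ma}.

\section{Invariant Measures for the Resolvent Flows}\label{flows}

The results of this section are essentially those of \cite{KV,KMV}. We give proofs because we need general coefficients and polynomial control of the constants. Here $C$ denotes an absolute constant. We use the classical identities
\begin{equation}\label{ric}
\mp m_\pm'+m_\pm^2=u+k^2,\qquad g_k'=g_k(m_--m_+),
\end{equation}
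and, for smooth $u$, $g_k'''=4(u+k^2)g_k'+2u'g_k$.

\begin{lem}\label{weyl} Let $A\ge2$, and let $u,\tilde u\in\mathcal C$ be periodic with $\|u\|,\|\tilde u\|\le A$. If $|k|^2\le A$ and $|\im k^2|\ge1/A$, then $|m_\pm|+|g_k|\le A^C$ and
\[
|m_\pm(x)-\tilde m_\pm(x)|\le A^C\sum_ne^{-|x-n|/A^C}[u-\tilde u]_n.
\]
For all $|k|\ge1$ on a fixed ray, $|m_\pm|\lesssim|k|A^C$.
\end{lem}

\begin{proof} It suffices to treat $m_+(0)$. Let $\mathfrak a(f,h)=\int_0^\infty f'\bar h'+(u+k^2)f\bar h$. Integration by parts gives $|\int_n^{n+1}uF|\le C[u]_n\|F\|_{W^{1,1}(n,n+1)}$, and so $|\int u|f|^2|\le\frac12\|f'\|_2^2+CA^2\|f\|_2^2$. Taking first the imaginary and then the real part of $\mathfrak a(f,f)$, we get $|\mathfrak a(f,f)|\ge A^{-C}\|f\|_{H^1}^2$. Such a bound persists for $\mathfrak a(e^{-\beta x}f,e^{\beta x}f)$ if $\beta$ is a sufficiently negative power of $A$. By the Lax--Milgram lemma, the solution with $\psi_+(0)=1$ depends analytically on $u$ and has $\|e^{\beta x}\psi_+\|_{H^1}\le A^C$. Now use
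\[
m_+=\mathfrak a(\psi_+,\psi_+),\qquad m_+-\tilde m_+=\int_0^\infty(u-\tilde u)\psi_+\tilde\psi_+.
\]
Since $1\le2\|\psi_+\|_2\|\psi_+'\|_2$, we have $\im m_+/\im k^2=\|\psi_+\|_2^2\ge A^{-C}$. The same holds for $m_-$, which bounds $g_k$. The last claim follows by passing to $|k|^{-2}u(x/|k|)$.
\end{proof}

Thus a resolvent field $X$ is real analytic on the Banach space of $L$-periodic elements of $\mathcal C$, and has a local flow there. Smooth data stay smooth, since $X$ gains a derivative. By the third order equation for $g_k$, the equation $u_t=X(u)$ is the compatibility condition for
\[
\psi''=(u+w)\psi,\qquad\psi_t=B\psi'-\tfrac12B'\psi,\qquad B(w)=\sum_k\frac{c_kg_k}{2(w-k^2)}.
\]
The time evolution of $(\psi,\psi')$ has the matrix
\begin{equation}\label{V}
V(w)=\sum_k\frac{c_kg_k}{2(w-k^2)}\begin{pmatrix}\frac12(m_+-m_-)&1\\ w-k^2+m_+m_-&\frac12(m_--m_+)\end{pmatrix},
\end{equation}
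with $m_\pm$ evaluated at $k$. Let $T(b,a;w)$ be the matrix carrying $(\psi,\psi')$ from the space-time point $a$ to $b$. It has determinant one, is analytic for $w$ different from the $k^2$, and is real for real $w$. It conjugates the monodromy matrices at $a$ and $b$. So the spectrum is conserved, and $\psi_\pm$ remain Weyl solutions under the evolution.

For $w=\kappa^2$, put $2\kappa y_\kappa=\log(\psi_-/\psi_+)$, normalized by $y_\kappa(0,0)=0$. Then
\begin{equation}\label{rhoj}
\partial_xy_\kappa=\rho_\kappa:=\frac1{2\kappa g_\kappa},\qquad
\partial_ty_\kappa=j_\kappa:=B(\kappa^2)\rho_\kappa=\sum_k\frac{c_k}{4k(\kappa^2-k^2)}\frac{\rho_\kappa}{\rho_k},
\end{equation}
and $\psi_\pm$ are constant multiples of $\sqrt{g_\kappa}\,e^{\mp\kappa y_\kappa}$. Writing $\delta y=y(b)-y(a)$, and taking continuous branches of the roots, we obtain
\begin{gather}
T(b,a;\kappa^2)=P(b)\diag(e^{\kappa\delta y_\kappa},e^{-\kappa\delta y_\kappa})P(a)^{-1},\quad P=\sqrt{g_\kappa}\begin{pmatrix}1&1\\m_-&-m_+\end{pmatrix},\label{TP}\\
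\sinh(\kappa\,\delta y_\kappa)=\kappa\sqrt{\rho_\kappa(a)}\sqrt{\rho_\kappa(b)}\;T_{12}(b,a;\kappa^2).\label{sinh}
\end{gather}
These statements pass from smooth data to all periodic $u\in\mathcal C$ by Lemma \ref{weyl}. We write $T^X$ and $y_\kappa^X$ for $T$ and $\delta y_\kappa$ when $a=(0,0)$ and $b=(0,1)$.

\begin{prop}\label{per} On $L$-periodic data the resolvent flows are global. They preserve $L$-periodic white noise, with or without the mean zero condition. Moreover $e^Xe^Y=e^{X+Y}$, and
\begin{equation}\label{cocycle}
y_\kappa^{X+Y}(u)=y_\kappa^X(e^Yu)+y_\kappa^Y(u),\qquad T^{X+Y}(u)=T^X(e^Yu)\,T^Y(u).
\end{equation}
\end{prop}

\begin{proof} The mean of $u$ and the bottom $\lambda_0$ of the spectrum are conserved. In the Miura representation $u=\phi'+\phi^2+\lambda_0$ they determine $\int_0^L\phi^2$. So $u(t)$ is bounded in $H^{-1}$ of the circle. This bounds the resolvent from $H^{-1}(\R)$ to $H^1(\R)$, hence $\sup|g_k|$, hence $\|X(u(t))\|$. The flow is therefore global.

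The evolution of $\psi_\pm$ shows that the derivative of $g_\kappa$ in the direction $g_k'$ is
\[
(g_kg_\kappa'-g_k'g_\kappa)/(2\kappa^2-2k^2).
\]
This is symmetric in $k$ and $\kappa$, so the fields commute. By partial fractions it also gives $XB^Y-YB^X=B^X(B^Y)'-(B^X)'B^Y$. Since $X\rho_\kappa=(B^X\rho_\kappa)'$, this says that $Xj^Y_\kappa=Yj^X_\kappa$. With (\ref{TP}), that proves (\ref{cocycle}).

Let $\Pi$ be a Fej\'er operator. The equation $u_t=\Pi X(\Pi u)$ moves finitely many nonconstant Fourier modes. It is divergence free, because the derivative of $g_k$ in $u$ has a symmetric kernel (minus the square of the Green function) while $\partial_x$ is antisymmetric. It conserves the $L^2$ norm of these modes, because integrating the third order equation gives $\int_0^Lug_k'=0$. So it preserves white noise. The truncated fields are Lipschitz on bounded sets, uniformly in $\Pi$, and converge pointwise to $X$. Hence their flows converge to $e^{tX}$.
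\end{proof}

Say that $X$ has {\it complexity} at most $A$ if the number of nodes and all of $|c_k|$, $|k|^2$, $|\im k^2|^{-1}$ are at most $A$. Then $\|X(u)\|\le A^C$ whenever $\|u\|\le A$. For $L$-periodic white noise data, invariance and a union bound over times spaced by $A^{-C}$ give
\begin{equation}\label{sup}
\mathbb P\Big(\sup_{|t|\le A}\|u(t)\|>a\Big)\le LA^Ce^{-ca^2},\qquad 2\le a\le A.
\end{equation}
For two periodic solutions bounded by $A$, Lemma \ref{weyl} and Gronwall's inequality give
\begin{equation}\label{speed}
[u(t)-\tilde u(t)]_n\le e^{A^C}\sup_re^{-|n-r|/A^C}[u(0)-\tilde u(0)]_r,\qquad|t|\le A.
\end{equation}

Now let $u$ be white noise on $\R$. For $L$ a power of $2$, let $u^L$ be the periodic extension of its restriction to $[-L/2,L/2]$. Take $A=L^{\epsilon_0}$, with $\epsilon_0>0$ so small that each power $A^C$ in this section is at most $L^{1/4}$. Apply (\ref{sup}) and (\ref{speed}) to the pairs $(u^L,u^{2L})$, $(u^{2L},u^{4L})$, and so on. It follows that
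\[
e^{tX}u:=\lim_{L\to\infty}e^{tX}u^L
\]
exists almost surely and has law $Q$. If $X$ has complexity at most $A$, then outside an event of probability $O_p(L^{-p})$, for every $p$,
\begin{equation}\label{approx}
[e^{tX}u-e^{tX}u^L]_n\le e^{-\sqrt L}\qquad(|n|\le L/4,\ |t|\le A).
\end{equation}
By Lemma \ref{weyl}, (\ref{V}) and Gronwall's inequality, $T^{tX}(w)$ and $y_\kappa^{tX}$ converge too. The error is $O(1/L)$ provided $w=\kappa^2$ has modulus at most $A$ and distance at least $1/A$ from the $k^2$ (and, for $y_\kappa$, from $\R$). Applying (\ref{speed}) to the data $(e^Yu)^L$ and $e^Yu^L$ shows that $e^Xe^Y=e^{X+Y}$ and (\ref{cocycle}) hold almost surely on the line.

The Weyl discs of a finite interval depend continuously on $u\in\mathcal C$. So $m_\pm$ are continuous at each potential in the limit point case. Thus on the line, too, $T^X$ relates the Weyl functions of $u$ and $e^Xu$ as in (\ref{lax}), with $\Lambda_-/\Lambda_+=\exp(2\kappa y_\kappa^X)$.

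\section{Conserved Densities on Wiener Space}\label{static}

Put $|X|=\max|c_k|$ and $\mu_n(X)=\sum_kc_kk^{-n}\in\R$. Fix $\eta=10^{-4}$, $n_0=10^5$ and $n_1=10^6$.

In this section $N$ is large, $X$ has its nodes in $N\K$ for a fixed finite set $\K$, and $|X|\lesssim N^3$. The data are $L$-periodic white noise, where $L$ is a fixed power of $N$ with $L^{\epsilon_0}\ge N^{10}$. An event has {\it overwhelming probability} if its complement has probability $O_p(N^{-p})$ for all $p$. We write $F\prec a$ if for each $\epsilon>0$ the event $|F|\le N^\epsilon a$ has overwhelming probability. The parameter $\kappa$ lies on finitely many fixed rays, with
\[
N^{1/3}\le M\le|\kappa|\le c_0N,\qquad c_0=\tfrac12\min(1,\min_\K|k|).
\]
Constants may depend on $\K$, on the rays, and on the exponent of the $L^p(\mathbb P)$ norm $\|\cdot\|_p$.

With $m_\pm=\kappa(1+v_\pm)$, the Riccati equation (\ref{ric}) becomes
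\[
v_\pm(x)=v^{(1)}_\pm(x)-\kappa\int_0^\infty e^{-2\kappa s}v_\pm(x\pm s)^2ds,\qquad v_\pm^{(1)}(x)=\frac1\kappa\int_0^\infty e^{-2\kappa s}u(x\pm s)\,ds.
\]
The Gaussian fields $v^{(1)}_\pm$ have variance $O(|\kappa|^{-3})$, and $\sup_x|v_\pm^{(1)}|\prec|\kappa|^{-3/2}$. So with overwhelming probability the equation is solved by a convergent power series in $v_\pm^{(1)}$. The resulting $\psi_\pm$ decay at $\pm\infty$, so they are the Weyl solutions, and
\begin{equation}\label{v}
\sup_x|v_\pm|\prec|\kappa|^{-3/2},\qquad\rho_\kappa=1+\tfrac12(v_++v_-).
\end{equation}
The same holds at the nodes $k$.

Let $F$ be a combination of boundedly many $\rho_\kappa$ and $j_\kappa$, with bounded coefficients. The coefficients in (\ref{rhoj}) are bounded, so expansion in powers of $u$ gives
\begin{equation}\label{exp}
\Big\|F(x)-\sum_{n<60}F^{(n)}(x)\Big\|_p\lesssim N^{-29}.
\end{equation}
On the exceptional event we used Lemma \ref{weyl}. Each $F^{(n)}(x)$ is a finite sum of products of $n$ fields $v^{(1)}$, integrated against measures of bounded mass with exponential tails on the scale $1/M$ around $x$. Wick's formula gives
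\begin{equation}\label{wick}
|\operatorname{Cov}(F^{(n)}(0),\tilde F^{(n)}(x))|\lesssim M^{-3n}e^{-cM|x|},\qquad|x|\le L/2.
\end{equation}
In the means and integrated covariances of these polynomials we may replace periodic noise by noise on $\R$, with an error $O(e^{-cL})$.

\begin{lem}\label{mean} Let $\gamma_r=-\frac14$ for even $r$ and $\gamma_r=0$ for odd $r$. If $|\kappa|\le N^{1-\eta}$, then
\[
\E j_\kappa=\sum_{r=0}^{n_1-3}\mu_{r+3}(X)\,\kappa^r\big(\gamma_r+O(|\kappa|^{-3})\big)+O(N^{-20}).
\]
\end{lem}

\begin{proof} Terms of odd degree have mean zero. Let $e_n(k,\kappa)$ be the mean of the term of degree $2n$ in $\rho_\kappa/\rho_k$. By Wick's formula it is a finite sum of monomials in $k^{\pm1},\kappa^{\pm1}$ times convergent integrals of $e^{-k\ell_1-\kappa\ell_2}$ over polyhedral cones, with $\ell_1,\ell_2$ linear. So it is rational. By scaling it is homogeneous of degree $-3n$, and it is $O(\kappa^{-3n})$ for real $k\ge\kappa>0$. Hence
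\[
\frac{e_n(k,\kappa)}{4k(\kappa^2-k^2)}=k^{-3}\kappa^{-3n}\phi_n(\kappa/k),
\]
with $\phi_n$ analytic at $0$ and $\phi_0(s)=-\frac14(1-s^2)^{-1}$. Expand $\phi_n$ to order $n_1-3$, multiply by $c_k$ and sum. The Taylor remainders contribute $O(N^{-\eta(n_1-2)})$.
\end{proof}

Let $\ell_F(\xi)$ be the Fourier multiplier of $F^{(1)}$. Let $s_F(\xi)$ be the value of the symmetric bilinear form of $F^{(2)}$ on the pair $(e^{i\xi x},e^{-i\xi x})$. Put
\[
a_\kappa(\xi)=\frac2{4\kappa^2+\xi^2},\qquad W(\xi)=-\sum_k\frac{c_k}{2k}a_k(\xi).
\]
Then
\begin{equation}\label{symb}
\begin{aligned}
\ell_{\rho_\kappa}&=a_\kappa,& s_{\rho_\kappa}&=-a_\kappa/4\kappa^2=\xi^{-2}\big(a_\kappa-a_\kappa(0)\big),\\
\ell_{j_\kappa}&=a_\kappa W,\quad& s_{j_\kappa}&=\xi^{-2}\big(a_\kappa\,(\xi W)'-a_\kappa(0)W(0)\big).
\end{aligned}
\end{equation}
The first line is read off from the equation for $v_\pm$. For the second, note that $\rho_\kappa/\rho_k$ has the symbols $a_\kappa-a_k$ and $s_{\rho_\kappa}-s_{\rho_k}-a_k(a_\kappa-a_k)$, and use $a_\kappa-a_k=2(k^2-\kappa^2)a_\kappa a_k$ and $a_k'=-\xi a_k^2$.

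Call $F$ {\it neutral} if $\ell_F(0)=0$. Let $1\le R\le N^8$, let $\chi$ be a real function on $\R$ with support in $[0,R]$ and total variation $O(1)$, and write $F[\chi]=\int(F-\E F)\chi\,dx$.

\begin{lem}\label{var} We have $\|F[\chi]\|_p\lesssim M^{-2}R^{1/2}$ and $\|s_F\|_{L^2}\lesssim M^{-7/2}$. If $F$ is neutral, then
\[
\|F[\chi]\|_p\lesssim(\|s_F\|_{L^2}+M^{-5})R^{1/2}+M^{-5/2}.
\]
If $F,\tilde F$ are real and neutral, and $R\ge M^5$, then
\[
\E\,F[\chi]\tilde F[\chi]=\frac1\pi\int\chi^2\int s_Fs_{\tilde F}+O(M^{-17/2}R).
\]
\end{lem}

\begin{proof} By (\ref{wick}) and hypercontractivity, $\|F^{(n)}[\chi]\|_p\lesssim M^{-(3n+1)/2}R^{1/2}$. The remainder in (\ref{exp}) contributes $O(N^{-21})$. If $F$ is neutral, then $|\ell_F|\lesssim M^{-2}\min(1,|\xi|/M)$. So $F^{(1)}$ is the derivative of a stationary Gaussian field of variance $O(M^{-5})$, and $\|F^{(1)}[\chi]\|_p\lesssim M^{-5/2}$. For $n=2$ the covariance in (\ref{wick}) has integral $\pi^{-1}\int s_F\overline{s_{\tilde F}}$, which is therefore $O(M^{-7})$. Since $\int\chi(x)\chi(x+h)dx=\int\chi^2+O(|h|)$, the covariance of $F^{(2)}[\chi]$ and $\tilde F^{(2)}[\chi]$ is this integral times $\int\chi^2$, up to $O(M^{-8})$. All the claims follow.
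\end{proof}

Let $y$ be a combination of the $y_\kappa$, with density $\rho=y_x$ and current $j=y_t$. Test $\rho_t=j_x$ against $\chi_R=(1-x/R)1_{[0,R]}$. This gives
\begin{equation}\label{flux}
y(0,t)-t\,\E j=\rho[\chi_R](0)-\rho[\chi_R](t)+\frac1R\int_0^tj[1_{[0,R]}](s)\,ds.
\end{equation}
Since white noise is invariant, Lemma \ref{var} bounds every term on the right.

Call a resolvent field $Y$ {\it fast} if $\mu_n(Y)=0$ for $3\le n\le n_1$. For the rest of the section the field is a fast $Y$ with $|Y|\le N^3$. Then every $j_\kappa$ is neutral, and $\E j_\kappa=O(N^{-20})$ for $|\kappa|\le N^{1-\eta}$. Also $(\xi W)'=U(\xi/N)$, where $U$ depends only on the vector $(N^{-3}c_{Nk})_{k\in\K}$, depends on it linearly and injectively, and satisfies $|U(\xi)|\lesssim\min(\xi^{10},\xi^{-2})$.

Fix a conjugation invariant set $\Omega\subset\mathbb H$ of $n_0+2$ points of modulus one. Define weights $\alpha_\omega,\beta_\omega$ by
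\[
\sum_{\omega\in\Omega}\alpha_\omega\omega^{2r}=\delta_{r,0},\qquad\sum_{\omega\in\Omega}\beta_\omega\omega^{2r}=\delta_{r,-1},\qquad-1\le r\le n_0.
\]
The function $\bar y_M=\sum\alpha_\omega y_{M\omega}$ is real. Its density $\bar\rho_M$ and current $\bar\jmath_M$ are neutral, and by (\ref{symb})
\begin{equation}\label{sbar}
s_{\bar\rho_M}=2\xi^{-4}h(\xi/M),\quad s_{\bar\jmath_M}=2\xi^{-4}h(\xi/M)U(\xi/N),\quad h(\xi)=\sum_\omega\frac{\alpha_\omega\xi^2}{\xi^2+4\omega^2}.
\end{equation}
Here $|h|\lesssim\min(1,\xi^4)$ and $|h-1|\lesssim|\xi|^{-5}$. Set
\[
M_i=N^{1-(i+1)\eta},\qquad M_*=M_{57}\ge N^{0.99},\qquad J_t=\bar y_{M_*}(0,t).
\]

\begin{lem}\label{shift} For $|t|\le N^7$ we have $\|J_t\|_p\lesssim N^{-7/2}(|t|+N^5)^{1/2}$. If $|Y|=N^3$ and $t=N^7$, then $\|J_t\|_2\ge c>0$.
\end{lem}

\begin{proof} Write $\bar y_{M_*}$ as a sum of differences $\bar y_M-\bar y_{2M}$, for $M=M_*,2M_*,\dots$, and a last term $\bar y_M$ with $c_0N/2<M\le c_0N$. By (\ref{sbar}) each of these has
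\[
\|s_\rho\|_{L^2}\lesssim M^{-7/2},\qquad\|s_j\|_{L^2}+M^{-5}\lesssim N^{-7/2}(M/N)^5.
\]
Use (\ref{flux}) with $R=(|t|+N^5)(M/N)^8$. The centered term has $L^p$ norm at most a constant times $N^{-7/2}(|t|+N^5)^{1/2}(M/N)^{1/2}+N^{-2}$. Summing over $M$, and using $\E J_t=O(N^{-13})$, we get the upper bound.

For the lower bound, consider the real analytic function
\[
G(\lambda)=\int_0^\infty\xi^{-8}U(\xi)h(\xi/\lambda)\,d\xi,\qquad\lambda>0.
\]
For $0<\re s<2$ its Mellin transform is $\int_0^\infty\xi^{s-8}U\,d\xi\cdot\int_0^\infty\xi^{-s-1}h\,d\xi$. Both factors are analytic and neither vanishes identically. So $G$ does not vanish identically on $(0,c_0]$. By compactness of the set of coefficient vectors with $|Y|=N^3$, we can choose $\lambda$ from a fixed finite subset of $(0,c_0]$ so that $|G(\lambda)|\ge c$.

Let $t=N^7$ and $R=\Gamma t$, where $\Gamma$ is a large constant. Let $\chi$ be a fixed smooth bump supported in $[0,1]$, and put
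\[
I(s)=\bar\jmath_{M_*}[\chi(\cdot/R)](s),\qquad H(s)=\bar\rho_{\lambda N}[\chi(\cdot/R)](s).
\]
By (\ref{sbar}), $\int s_{\bar\jmath_{M_*}}s_{\bar\rho_{\lambda N}}=8N^{-7}(G(\lambda)+o(1))$. For large $N$, Lemma \ref{var} gives
\[
\|I(s)\|_2+\|H(s)\|_2\le C\Gamma^{1/2},\qquad|\E\,I(s)H(s)|\ge c\Gamma,
\]
with constants independent of $\Gamma$. Since $\dot H=-R^{-1}\bar\jmath_{\lambda N}[\chi'(\cdot/R)]$, it also gives $\|H(s)-H(0)\|_2\le C\Gamma^{-1/2}$ for $0\le s\le t$. Therefore
\[
\Big|\E\,H(0)\int_0^tI(s)\,ds\Big|\ge t(c\Gamma-C).
\]
On the other hand, $\int_0^tI$ is the integral against $\chi(x/R)dx$ of translates of $J_t-\E J_t$. So the left side is at most $C\Gamma^{1/2}R\|J_t\|_2$. Now fix $\Gamma$ large.
\end{proof}

\section{Fast Flows and Translations}

We keep the setting above, with $Y$ fast and $|Y|\le N^3$. Let $\tau_su=u(\cdot+s)$.

\begin{prop}\label{key} For each $|t|\le N^7$ the following hold with overwhelming probability.

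(i) Suppose $\kappa\in\mathbb H$, $|\kappa|\le N^{1/2}$, $|t||\kappa|^2\le N^{7.3}$, and $|\rho_\kappa|\le N^{0.01}$ at all times between $0$ and $t$. Then $|y_\kappa(x-J_t,t)-y_\kappa(x,0)|\le N^{-1/6}$ for $|x|\le N^{1/2}$.

(ii) $[e^{tY}u-\tau_{J_t}u]_n\le N^{-1/50}$ for $|n|\le N^{1/3}$.
\end{prop}

Section \ref{static} controls $y_\kappa$ only for large $\kappa$. We reach small $\kappa$ through the analyticity of $T$ in $w$.

With overwhelming probability, the following bounds hold for all $x$, all times in $[-N^7,N^7]$, and $1\le i\le57$. First,
\begin{equation}\label{good1}
\|u\|\le N^{0.01},\qquad|v_\pm|\le N^{-1.48}\quad\text{at all parameters in }N\K\cup M_i\Omega.
\end{equation}
Second, between $(x,s)$ and $(x,s')$ with $|s-s'|\le N^{4.5}$,
\begin{equation}\label{good2}
|\omega^2\delta y_{M_i\omega}-\tilde\omega^2\delta y_{M_i\tilde\omega}|\le N^{-1.2},\qquad\omega,\tilde\omega\in\Omega.
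\end{equation}
At a fixed time, (\ref{good1}) follows from (\ref{sup}) and (\ref{v}). The combination in (\ref{good2}) has a neutral density. So for fixed $x,s,s'$, (\ref{flux}) with $R=N^{4.5}$ bounds its $L^p$ norm by $CM_*^{-7/2}N^{2.25}\lesssim N^{-1.21}$. By (\ref{sup}) and Lemma \ref{weyl}, the $v_\pm$ are Lipschitz in time and the $y_\kappa$ in both variables, with constant $N^C$. A union bound over a polynomially fine net then makes the estimates uniform. We now argue deterministically on this event.

Let $\mathbb D_i=\{|w|\le M_i^2\}$. A function $f$ which is analytic and bounded by $1$ on $\mathbb D_{i-1}$ differs on $\mathbb D_i$ from its Taylor polynomial of degree $n_0$ by $O(N^{-20})$. With $f_\omega=f(M_i^2\omega^2)$, it follows that
\begin{gather}
\sum\alpha_\omega f_\omega=f(0)+O(N^{-20}),\qquad\sum\beta_\omega f_\omega=O(N^{-20}),\label{int1}\\
\sup_{\mathbb D_i}|f|\lesssim\max_\omega|f_\omega|+N^{-20}.\label{int2}
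\end{gather}
For a $2\times2$ matrix $S$, let $|S|_N$ be the operator norm of $\diag(1,N)^{-1}S\diag(1,N)$. In particular $N|S_{12}|\le|S|_N$.

\begin{lem}\label{step} Let $1\le i\le57$, and let $a=(x,s)$, $b=(x',s')$ satisfy $|s-s'|\le N^{-1.2+i/10}$ and $|x-x'|\lesssim N^{-1.2}$. Then $\delta y_\kappa=O(N^{-1.2})$ for $\kappa\in M_i\Omega$. For $w\in\mathbb D_i$ the matrix $T=T(b,a;w)$ satisfies
\[
|T-I|_N\lesssim N^{-0.19},\qquad T_{12}=\delta\bar y_{M_i}+O(N^{-2.68}+|w|N^{-3}).
\]
\end{lem}

\begin{proof} We use induction on $i$. Join $a$ to $b$ by moving first in time and then in space. We claim that for every point $b'$ of this path
\begin{equation}\label{apriori}
|T(b',a;w)-I|_N\lesssim N^{-0.09},\qquad w\in\mathbb D_{i-1}.
\end{equation}
For the motion in space, let $\sigma$ be the primitive of $u$ vanishing at $x$. The system for $(\psi,\psi'-\sigma\psi)$ has the matrix $\left(\begin{smallmatrix}\sigma&1\\w-\sigma^2&-\sigma\end{smallmatrix}\right)$, which is $O(N)$ in $|\cdot|_N$. As $|\sigma|\lesssim N^{0.01}$, this part of the path contributes $I+O(N^{-0.2})$. For the motion in time with $i=1$, (\ref{V}) and (\ref{good1}) give $|V|_N\lesssim N$, and the duration is at most $N^{-1.1}$. For $i>1$, split the time interval into $\lceil N^{1/10}\rceil$ equal parts and multiply the bounds from step $i-1$. This proves (\ref{apriori}).

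Consequently $|wT_{12}^2|\lesssim N^{-0.18}$, and
\[
f(w)=w^{-1/2}\operatorname{arcsinh}\big(w^{1/2}T_{12}(w)\big)=T_{12}-\tfrac16wT_{12}^3+\cdots
\]
is analytic and bounded by $1$ on $\mathbb D_{i-1}$, with $f(0)=T_{12}(0)$. Let $\kappa=M_i\omega$. By (\ref{sinh}) and (\ref{apriori}), $\sinh(\kappa\delta y_\kappa)$ is small all along the path. By continuity so is $\kappa\delta y_\kappa$. Hence (\ref{sinh}) and (\ref{good1}) give
\begin{equation}\label{fy}
f_\omega=\big(1+O(N^{-1.48})\big)\,\delta y_{M_i\omega}.
\end{equation}
By (\ref{good2}), and since $\rho_\kappa=O(1)$, there is a number $\gamma$ such that $\delta y_{M_i\omega}=\gamma\omega^{-2}+O(N^{-1.2})$ for all $\omega$. The second relation in (\ref{int1}) now reads $\gamma=O(N^{-1.48}|\gamma|+N^{-1.2})$. So $\gamma$ and all the $\delta y_{M_i\omega}$ are $O(N^{-1.2})$.

By (\ref{TP}) and (\ref{good1}), $\diag(1,\kappa)^{-1}T(\kappa^2)\diag(1,\kappa)=I+O(N^{-0.2})$. As $N/M_i\le N^{0.01}$, we get $|T-I|_N\lesssim N^{-0.19}$ at the points $M_i^2\omega^2$, and then on $\mathbb D_i$ by (\ref{int2}). Finally, (\ref{int1}) and (\ref{fy}) give $T_{12}(0)=\delta\bar y_{M_i}+O(N^{-2.68})$, and the Schwarz lemma gives $|T_{12}(w)-T_{12}(0)|\lesssim|w|M_i^{-2}N^{-1.19}\le|w|N^{-3}$.
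\end{proof}

\begin{proof}[Proof of Proposition \ref{key}] Write $\bar y=\bar y_{M_*}$. By (\ref{good1}), $\partial_x\bar y=1+O(N^{-1.48})$. So the level curve of $\bar y$ through $(x,0)$ is the graph of a continuous function $x(s)$. Lemma \ref{shift} gives $J_t\prec1$. Hence for $|x|\le N^{1/2}$,
\begin{equation}\label{level}
x(t)=x-J_t+O(N^{-0.98}).
\end{equation}

Apply Lemma \ref{step} with $i=57$ and $x=x'$. It shows that the curve moves by $O(N^{-1.2})$ in any time up to $N^{4.5}$. We may therefore apply it again to two points of the curve whose times differ by at most $N^{4.5}$. For these points $\delta\bar y=0$. If $\kappa$ is as in (i), then (\ref{sinh}) and continuity along the curve give
\[
|\delta y_\kappa|\lesssim N^{0.01}(N^{-2.68}+|\kappa|^2N^{-3}).
\]
Adding at most $1+|t|N^{-4.5}$ such increments, we get $|y_\kappa(x(t),t)-y_\kappa(x,0)|\lesssim N^{-0.17}$. With (\ref{level}) this proves (i).

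For (ii) take $\kappa=e^{i\pi/4}$. By (\ref{sup}) and Lemma \ref{weyl}, the functions $m_\pm$ and $\rho_\kappa^{\pm1}$ are uniformly $\prec1$, so (i) applies. At the times $0$ and $t$ the primitive of $u$ has H\"older-$\frac13$ seminorm $\prec1$, uniformly over unit intervals. By (\ref{ric}) the same is true of $m_\pm$, and of $y_\kappa''=\rho_\kappa(m_+-m_-)$. Interpolating between $C^0$ and $C^{7/3}$, we find that the difference in (i) is $\prec N^{-1/42}$ in $C^2$. Now (ii) follows from
\[
m_-=\kappa y_\kappa'-\frac{y_\kappa''}{2y_\kappa'},\qquad\int_a^bu=m_-(b)-m_-(a)+\int_a^b(m_-^2-\kappa^2).\qedhere
\]
\end{proof}

Suppose now that $|t|\lesssim N^{7-\epsilon}$, with $0<\epsilon\le1$. Then $J_t\prec N^{-\epsilon/2}$. By (ii) and the H\"older bound just used, there is $c=c(\epsilon)>0$ such that with overwhelming probability
\begin{equation}\label{still}
[e^{tY}u-u]_n\le N^{-c},\qquad|n|\le N^{1/3}.
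\end{equation}

We return to white noise on $\R$, and put $D_p(X)=\|d(e^Xu,u)\|_p$.

\begin{cor}\label{two} Let $Y$ be fast, with nodes in $N\K$. If $|Y|\lesssim N^{10-\epsilon}$, then $D_p(Y)\lesssim N^{-c(\epsilon)}$ for all $p<\infty$. If $|Y|=N^{10}$ and $N$ is large, then $D_1(Y)\ge c(\K)>0$.
\end{cor}

\begin{proof} Write $Y=tY_0$ with $|Y_0|=N^3$. The first claim follows from (\ref{still}) and (\ref{approx}). In the second $t=N^7$, and $d(e^Yu,\tau_{J_t}u)\to0$ in probability by (ii) and (\ref{approx}). Lemma \ref{shift} and the Paley--Zygmund and Chebyshev inequalities give $\mathbb P(c\le|J_t|\le C)\ge c$. White noise is almost surely not periodic, so $\min_{c\le|s|\le C}d(\tau_su,u)>0$ almost surely. Choose $\delta>0$ so that this minimum exceeds $\delta$ with probability at least $1-c/2$. Then $\mathbb P(d(\tau_{J_t}u,u)>\delta)\ge c/2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

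Parts (a) and (c) are cases of the following dichotomy.

\begin{thm}\label{dich} Let $X_N$, $N=2,4,8,\dots$, be resolvent fields with nodes in $N\K$.

(i) Suppose that $|X_N|\lesssim N^{10-\epsilon}$ for some $\epsilon>0$, and that $\mu_n(X_N)\to\mu_n$ for $3\le n\le9$. Then $e^{tX_N}u$ converges in probability, uniformly for bounded $t$. The limit $\mathcal S^\mu_tu$ depends only on $\mu=(\mu_3,\dots,\mu_9)$, has law $Q$, and has a version continuous in $t$. Almost surely $\mathcal S_s^\mu\mathcal S_t^\nu=\mathcal S_1^{s\mu+t\nu}$.

(ii) If $|X_N|/N^{10}\to\infty$, there is no interval of times on which $e^{tX_N}u$ converges in probability.
\end{thm}

\begin{proof} By invariance and the group law, $\|d(e^Xu,e^Yu)\|_p=D_p(X-Y)$. So $D_p$ is even and subadditive. Taking $L$ comparable to $|t|^{-1/2}$ in (\ref{sup}) and (\ref{approx}), we also have
\begin{equation}\label{short}
D_p(tX)\lesssim|t|^{1/2}\quad\text{if $|t|\le 1$ and $X$ has complexity at most }|t|^{-\epsilon_0/2}.
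\end{equation}

(i) We may assume $\epsilon\le1$. Fix once and for all a set $\K_0$ and resolvent fields $Z_{n,N}=N^n\sum_{k\in\K_0}b_{n,k}g'_{Nk}$ with $\mu_r(Z_{n,N})=\delta_{nr}$ for $3\le n,r\le n_1$. For $N_1\le N$, with sums over $3\le n\le n_1$ and dyadic $N'$,
\begin{multline*}
X_N-\sum_n\mu_n(X_N)Z_{n,N_1}=\Big(X_N-\sum_n\mu_n(X_N)Z_{n,N}\Big)\\+\sum_{N_1<N'\le N}\Big(\sum_n\mu_n(X_N)(Z_{n,N'}-Z_{n,N'/2})\Big).
\end{multline*}
Each large bracket is fast. The moments with $n\le9$ are bounded, and $|\mu_n(X_N)|\lesssim N^{10-\epsilon-n}$ for $n\ge10$. So $|\mu_n(X_N)|(N')^n\lesssim(N')^{10-\epsilon}$ for all $n$ and $N'\le N$. By Corollary \ref{two}, $D_p$ of $t$ times the left side is $O(N_1^{-c})$ for bounded $t$.

Let $Z^\mu_{N_1}=\sum_{n\le9}\mu_nZ_{n,N_1}$. As $N\to\infty$ the coefficients of $\sum_n\mu_n(X_N)Z_{n,N_1}$ converge to those of $Z^\mu_{N_1}$. By (\ref{short}),
\[
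\limsup_{N\to\infty}\ \sup_{|t|\le t_0}D_p\big(t(X_N-Z^\mu_{N_1})\big)\lesssim N_1^{-c}.
\]
So $e^{tX_N}u$ is Cauchy, and its limit is also the limit of $e^{tZ^\mu_N}u$. Invariance passes to the limit. So does the group law, since by Lusin's theorem composition of measure preserving maps is continuous for convergence in probability. Taking $N_1$ to be a small power of $1/|t|$ and using (\ref{short}), we get $\|d(\mathcal S^\mu_tu,u)\|_p\lesssim|t|^{c'}$, with $c'>0$ independent of $p$. Kolmogorov's criterion gives a continuous version.

(ii) Suppose there is convergence on a closed interval, and let $\delta>0$. The closed sets
\[
\{t:\ D_1(t(X_N-X_{N'}))\le\delta\ \text{ for all }N,N'\ge N_1\}
\]
cover the interval. By Baire's theorem one of them has an interior point. Subadditivity and (\ref{short}) then give $D_1(tX_N)\le3\delta$ for all small $t$ and all $N\ge N_1$. Thus $D_1(t_NX_N)\to0$ whenever $t_N\to0$.

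Choose a power $q$ of $2$ for which the sets $q^l\K$ are disjoint. For each $N$, counting dimensions gives real numbers $a_0,\dots,a_{n_1}$ with $\max|a_l|=1$ such that $Y=\sum_la_lX_{q^lN}$ is fast. Its nodes lie in $N\bigcup_{l\le n_1}q^l\K$, and $|Y|\ge\min_l|X_{q^lN}|$. So $t_N=N^{10}/|Y|\to0$. By Corollary \ref{two},
\[
c\le D_1(t_NY)\le\sum_lD_1(t_Na_lX_{q^lN})\to0,
\]
a contradiction.
\end{proof}

{\it Parts (a) and (c).} For $m\le3$ a regularization has $|X_N|\lesssim N^9$ and $\mu_n(X_N)\to(-4)^{m+1}\delta_{n,2m+3}$, so (i) applies. By (\ref{mom}), the coefficient vectors $(b_k)$ of regularizations of $K_0,\dots,K_m$ are linearly independent. Hence $|X_N+\sum_{j<m}a_j(N)X_N^{(j)}|\ge cN^{2m+3}$, whatever the $a_j(N)$. For $m\ge4$, (ii) applies.

\smallskip
{\it Part (b).} Fix $t$. Let $Z_N=(-4)^{m+1}Z_{2m+3,N}$ and $Y_N=t(Z_N-Z_{N/2})$. Then $Y_N$ is fast and $|Y_N|\lesssim N^9$. Since $\sum_ND_1(Y_N)<\infty$, we have $e^{tZ_N}u\to\mathcal S_t^{(m)}u$ almost surely. We estimate on the circle of Section \ref{static}; the bounds transfer to the line by the remarks after (\ref{approx}). For $Y_N$, the time in Proposition \ref{key} is $O(N^6)$ and the shift is $\prec N^{-1/2}$. So with overwhelming probability
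\begin{equation}\label{tail}
|y_\kappa^{Y_N}|\le2N^{-1/6}\quad\text{whenever }|\kappa|\le N^{1/2}\text{ and }\sup|\rho_\kappa|\le N^{0.01}.
\end{equation}

Fix $r\ge1$ and a small $\epsilon>0$. For $|w|\le3r$ and $|\im w|\ge N^{-\epsilon}$, Lemma \ref{weyl} applies with $A=N^\epsilon$. With (\ref{still}), (\ref{tail}) and (\ref{TP}) it gives
\begin{equation}\label{near}
T^{Y_N}(w)=\pm I+O(N^{-c})
\end{equation}
for some $c>0$, with overwhelming probability. The sign is constant, by connectedness and conjugation symmetry. On the rectangle $|\re w|\le2r$, $|\im w|\le N^{-\epsilon}$, formula (\ref{V}) gives $|T^{Y_N}|\le\exp(N^C)$. Seen from a point with $|\re w|\le r$, the short sides have harmonic measure $O(\exp(-N^\epsilon))$. By the two constants theorem, (\ref{near}) holds on the whole disc $|w|\le r$.

Now $T^{tZ_N}$ is analytic for $|w|<cN^2$. By (\ref{cocycle}), (\ref{near}), invariance and the Borel--Cantelli lemma, there are signs for which $\pm T^{tZ_N}$ almost surely converges locally uniformly on $\C$. Its limit $T$ satisfies (\ref{lax}), by continuity of the Weyl functions, and
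\[
\log|\Lambda_-/\Lambda_+|=\lim_{N\to\infty}2\re\big(\kappa\,y_\kappa^{tZ_N}\big).
\]

Let $\kappa\to\infty$ on a ray, and choose $N$ with $|\kappa|^2\le N<2|\kappa|^2$. By the last claim of Lemma \ref{weyl}, (\ref{tail}) applies at every scale $N'>N$. So by (\ref{cocycle}) these scales together change $y_\kappa^{tZ_N}$ by $o(1)$ in probability. Apply Section \ref{static} to $X=N^{-2m}Z_N$ at time $N^{2m}t$. Lemma \ref{mean} gives
\[
\E\,y_\kappa^{tZ_N}=(-4)^m\kappa^{2m}t+o(|\kappa|^{2m}).
\]
Formula (\ref{flux}) with $R=N^{2m}$, and the first bound of Lemma \ref{var}, show that the standard deviation is $O(|\kappa|^{-2}N^m)=O(|\kappa|^{2m-2})$. This proves (\ref{order}). \qed

\section{Proof of Theorem \ref{circle}}

For $u\in H_0^{-1}$, let $\lambda_0<\lambda_1^-\le\lambda_1^+<\cdots$ be the periodic and antiperiodic eigenvalues of $-\partial_x^2+u$, and $\Delta$ its discriminant. Let $w_j(\lambda)$ be the branch of $\sqrt{(\lambda_j^+-\lambda)(\lambda_j^--\lambda)}$ which is analytic off the gap $[\lambda_j^-,\lambda_j^+]$ and asymptotic to $-\lambda$. The facts we need are reviewed in \cite[Sections 1--3]{KM}.

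\begin{thm}\label{birk} (Kappeler and P\"oschel \cite{KP}; Kappeler, M\"ohr and Topalov \cite{KMT})

(i) The eigenvalues are continuous on $H_0^{-1}$, and $((\lambda_j^\pm-j^2\pi^2)/j)_j$ is locally bounded in $\ell^2$. The Birkhoff map $u\mapsto(z_n)_{n\ge1}$, $z_n=\sqrt{I_n}e^{-i\theta_n}$, is a real analytic diffeomorphism of $H_0^{-1}$ onto $\{\sum|z_n|^2/n<\infty\}$. The actions $I_n$ and the eigenvalues determine each other. On smooth data each flow (\ref{hier}) fixes the actions, and rotates the angles at rates depending only on the actions.

(ii) There are real entire functions $\psi_n$, determined by the eigenvalues and continuous in $u$, such that
\[
\varphi_n(\lambda):=\frac{\psi_n(\lambda)}{\sqrt{\Delta(\lambda)^2-4}}=\frac{in\pi}{\sqrt{\lambda-\lambda_0}\,w_n(\lambda)}\prod_{j\ne n}\frac{\sigma_j^n-\lambda}{w_j(\lambda)},\qquad\sigma^n_j\in[\lambda_j^-,\lambda_j^+].
\]
The integral of $\varphi_n$ around the $j$th gap is $2\pi\delta_{nj}$. For smooth $u$ with $I_n>0$, the Gardner bracket satisfies $2\{\theta_n,\Delta(\lambda)\}=\psi_n(\lambda)$ \cite[Proposition F.3]{KP}.
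\end{thm}

Take $\im k<0$ from now on. The gradient of $\Delta(-k^2)$ is $g_k\sqrt{\Delta^2-4}$, up to a fixed sign. So the derivative of $\theta_n$ in the direction $g_k'$ is $\frac12\varphi_n(-k^2)$, where the sign is found by linearizing at $u=0$. Hence the time one flow of $2\re(cg_k')$ is
\begin{equation}\label{rot}
z_n\mapsto z_n\exp\big(-i\re(c\,\varphi_n(-k^2))\big).
\end{equation}
This holds for smooth $u$, and by continuity for all mean zero $u\in\mathcal C$ of period one.

\smallskip
{\it Part (a).} Let $\alpha\ne\beta$ be finitely supported multi-indices. Let $G$ be the conditional expectation of $z^\alpha\bar z^\beta$ given the actions; it exists since $|z^\alpha\bar z^\beta|$ is a function of the actions. By Proposition \ref{per} and (\ref{rot}), almost surely
\[
G=G\exp\Big(-i\re\Big(c\sum_n(\alpha_n-\beta_n)\varphi_n(-k^2)\Big)\Big)
\]
for all $(c,k)$ in a countable dense set. The periods of the $\varphi_n$ show that they are linearly independent, so $G=0$. Thus the conditional law is Haar measure on the torus $\{|z_n|^2=I_n\}$.

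\smallskip
{\it Part (b).} Let $S$ be a finite set of indices, and let $\varphi=\sum_{n\in S}a_n\varphi_n$ with $a\in\R^S\setminus\{0\}$. For $j\notin S$ the period of $\varphi$ around the $j$th gap vanishes. So $\sum a_n\psi_n$ has a zero $\sigma_j$ in that gap, whether the gap is open or collapsed. Therefore
\begin{equation}\label{form}
\varphi(\lambda)=\frac{i\,p(\lambda)}{\sqrt{\lambda-\lambda_0}\,\prod_{j\in S}w_j(\lambda)}\prod_{j\notin S}\frac{\sigma_j-\lambda}{w_j(\lambda)},
\end{equation}
with $p\not\equiv0$ real and entire. By the eigenvalue asymptotics, the infinite products here and in Theorem \ref{birk} are bounded above and below on the circles $|\lambda|=(l+\frac12)^2\pi^2$, uniformly for large $l$. They tend to $1$ along nonreal rays. Hence $p$ is a polynomial of degree less than $|S|$, and $\varphi(-k^2)$ is asymptotic to a nonzero real multiple of $k^{-2j-3}$, where $j=|S|-1-\deg p$.

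There are only $|S|$ possible orders of decay in a space of dimension $|S|$, so each occurs. In particular there is exactly one vector $a=a^S(u)$ with $p\equiv1$. None of its entries vanishes, since for $p\equiv1$ the numerator has no zero in the gaps indexed by $S$.

The vector $a^S$ is continuous on $H_0^{-1}$. Indeed, let $u_l\to u$, and pass to a subsequence along which every $\sigma_j(u_l)$ converges. Since $\sum_{j>J}(\lambda_j^+-\lambda_j^-)/j^2\lesssim J^{-1/2}$ uniformly in $l$, the functions (\ref{form}) with $p\equiv1$ converge locally uniformly off the cuts. Taking periods, we see that $a^S(u_l)$ converges to some $a$. Then $\sum a_n\varphi_n(u)$ has the form (\ref{form}) with $p\equiv1$, and so $a=a^S(u)$.

For smooth $u$ the gap lengths decay faster than any power. The product formula then gives an asymptotic expansion along rays,
\[
\tfrac12\varphi_n(-k^2)\sim\sum_{j\ge0}(-4)^{-j-1}\nu_n^{(j)}k^{-2j-3}.
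\]
Comparison with $g_k'\sim\sum_j(-4)^{-j-1}K_jk^{-2j-3}$ shows that $K_j$ acts by $z_n\mapsto\exp(-it\nu_n^{(j)})z_n$. This is trivially true also when $z_n=0$. By the case $S=\{1,\dots,m\}$ above, the matrix $(\nu_n^{(j)})_{1\le n\le m,\,0\le j<m}$ is invertible. Define $b_0,\dots,b_{m-1}$ by requiring that
\[
\nu_n:=\nu_n^{(m)}+\sum_{j<m}b_j\nu_n^{(j)}
\]
vanish for $n\le m$. For $n>m$ take $S=\{1,\dots,m,n\}$. Then $\sum_{l\in S}a_l^S\nu_l^{(j)}$ is $0$ for $j<m$ and $\frac12(-4)^{m+1}$ for $j=m$. Therefore
\[
\nu_n=\frac{(-4)^{m+1}}{2a_n^S}.
\]
The right side depends only on the actions, and is continuous on all of $H_0^{-1}$. By dominated convergence, $z_n\mapsto e^{-it\nu_n}z_n$ is a jointly continuous flow on $H_0^{-1}$. It extends the flow of $K_m+\sum_{j<m}b_jK_j$. It is a rotation of each torus $\{|z_n|^2=I_n\}$, so by part (a) it preserves $Q_0$. \qed

\end{document}
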